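\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
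\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\SG}{\mathfrak S}
\newcommand{\bM}{\mathbf M}
\newcommand{\one}{\mathbf 1}
\newcommand{\half}{\tfrac12}

\title[Fano varieties without toric Landau--Ginzburg models]{Fano varieties of Picard rank one without toric Landau--Ginzburg models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every sufficiently large dimension there is a smooth Fano variety of Picard rank one that does not degenerate to a normal toric variety. Such a variety has no toric Landau--Ginzburg model, contrary to a conjecture of Przyjalkowski. The obstruction is that its anticanonical Calabi--Yau divisors have no degenerations with maximally unipotent monodromy.
\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry predicts that a smooth Fano variety is encoded by a Laurent polynomial. The constant terms of the powers of this polynomial should count rational curves on the variety, and its Newton polytope should describe a toric degeneration.

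More precisely, a Laurent polynomial $f$ in $\dim X$ variables is called a \emph{weak Landau--Ginzburg model} of a smooth Fano variety $X$ if the generating series of the constant terms of the powers of~$f$ equals the regularized quantum period of $X$. Such a model is \emph{toric} if, in addition, it has a Calabi--Yau compactification and $X$ degenerates to a toric variety whose fan polytope is the Newton polytope of $f$; see \cite{PrzToric,KP}. We understand degenerations in the following broad sense.

\begin{definition}
A projective variety $X$ \emph{degenerates} to $X_0$ if $X$ and $X_0$ are fibres of a flat projective morphism to a smooth connected curve.
\end{definition}

\begin{conjecture}[{\cite[\S6.1]{Prz13}}]\label{conj:toric}
A toric Landau--Ginzburg model exists for each smooth Fano variety.
\end{conjecture}

The conjecture grew out of the case of Fano threefolds of Picard rank one, where it was proved in~\cite{Prz13,ILP}. It also holds for complete intersections in projective spaces; see the survey~\cite{PrzToric} for this and further cases. Recently Przyjalkowski and Shramov~\cite{PS} constructed a weak Landau--Ginzburg model and a matching toric degeneration for every smooth well formed Fano weighted complete intersection. On the other hand, singular Fano varieties may have no $\QQ$-Gorenstein toric degenerations, because their anticanonical systems may be empty~\cite{CH}. We prove that the conjecture fails for smooth varieties, even in Picard rank one.

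\begin{theorem}\label{thm:main}
In every sufficiently large dimension there is a smooth Fano variety $X$ with $\Pic(X)\cong\ZZ$ and very ample anticanonical class that does not degenerate to a normal toric variety.
\end{theorem}

\begin{corollary}\label{cor:LG}
In every sufficiently large dimension there is a smooth Fano variety of Picard rank one that has no toric Landau--Ginzburg model.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a statement about the anticanonical divisors of $X$. We say that a smooth projective variety $D$ of dimension $d$ has a \emph{maximal degeneration} if $D$ is a fibre of a smooth projective family over a smooth connected curve, and the monodromy on $H^d$ around some puncture of the curve has a Jordan block of size $d+1$.

\begin{theorem}\label{thm:cy}
In every sufficiently large dimension $d$ there is a simply connected smooth projective variety $D$ with $K_D\sim0$, $\Pic(D)\cong\ZZ$, and $h^{i,0}(D)=0$ for $0<i<d$, that has no maximal degeneration. One can take for $D$ a smooth anticanonical divisor on a variety from Theorem~\ref{thm:main}.
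\end{theorem}

Families of Calabi--Yau threefolds without maximally unipotent monodromy were found by Rohde~\cite{Ro}, Garbagnati and van Geemen~\cite{GvG}, and Cynk and van Straten~\cite{CvS}. They are obtained by resolving singular varieties, and have higher Picard rank.

\begin{remark}
Our varieties are zero loci of vector bundles on moduli spaces of Kronecker modules. We have not tried to make their dimension small. We do not know whether they have weak Landau--Ginzburg models.
\end{remark}

Let us outline the proof. The source of the obstruction is the sevenfold $Y$ that parametrizes pairs consisting of a cubic surface and a point of $\PP^3$. We show that log Calabi--Yau structures on $Y$ cannot degenerate maximally. Indeed, such a degeneration would induce one on the moduli space of cubic surfaces, where the only possibility is the toric structure given by the Sylvester form. The Clebsch cubic lies in the corresponding torus. Over it we would get an $\SG_5$-invariant maximal degeneration of a log Calabi--Yau structure on~$\PP^3$, and there are none.

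The variety $D$ has Picard rank one, so it is not fibred over $Y$. However, its Hodge structure is. By the Cayley trick, $H^d(D)$ occurs in the cohomology of a hyperplane section of a projective bundle. We choose the bundle so that, up to a finite cover, it has a rational map to $\PP^1\times Y$ whose fibres are weighted projective spaces. The hyperplane sections of these fibres have Hodge structures of Calabi--Yau type, and their Hodge line bundle serves as the moduli part in a canonical bundle formula. In this way a maximal degeneration of $D$ would produce one of $Y$.

This fibration is suggested by the hybrid phases of gauged linear sigma models~\cite{Wi}, and hypersurfaces of Calabi--Yau type go back to~\cite{CDP}. The birational part of the argument relies on the theorem of Figueroa, Filipazzi, Moraga, and Peng on $2$-complements~\cite{FFMP}. It is close in spirit to the study of equivariant coregularity in~\cite{LPT}.

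\medskip
In~\S\ref{sec:prelim} we collect what we need about complements. In~\S\ref{sec:cubics} we study the variety~$Y$. The Hodge-theoretic tools are prepared in~\S\ref{sec:hodge}, and the varieties $X$ and $D$ are constructed in~\S\ref{sec:kronecker}. The main results are proved in~\S\ref{sec:proofs}.

\subsection*{Conventions and notation}
The ground field is $\CC$, and toric varieties are normal. Projectivizations parametrize lines. We write $\SG_r$ for the symmetric group, and $\Omega$ for the standard twisted volume form on a projective space. A form and its divisor of zeros are denoted by the same letter.

By $(C,0)$ we denote a smooth pointed curve with a local parameter $t$, and we set $C^\circ=C\setminus\{0\}$. We shrink $C$ around $0$ and make finite base changes without further comment.

\section{Preliminaries}\label{sec:prelim}

We use the standard notions of the Minimal Model Program~\cite{KM,Ko}, including generalized pairs~\cite{BZ,Bi}. Boundaries may have negative coefficients. An \emph{lc place} is a quasi-monomial valuation with log discrepancy zero, taken up to scaling, and its \emph{rank} is the rational rank of its value group. An lc pair of dimension $m$ has \emph{coregularity zero} if it has an lc place of rank $m$. Equivalently, on a log resolution there are $m$ divisors with coefficient $1$ that meet at a point. This property is preserved by crepant pull-back under generically finite maps, in both directions.

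\begin{definition}
Let $Z$ be a normal projective variety of dimension $m$, and let $B$ be an effective $\QQ$-divisor such that $-(K_Z+B)$ is big. A \emph{degenerating complement} of $(Z,B)$ is a generalized lc pair $\Theta=(Z\times C,\Delta,\bM)$, with $\bM$ nef over $C$, such that
\[
K_{Z\times C}+\Delta+\bM_{Z\times C}\sim_\QQ0,\qquad \Delta\geqslant B\times C\ \text{ over } C^\circ,
\]
and such that $\Theta$ has an lc place over $0$. It is \emph{generically klt} if it is generalized klt over $C^\circ$, and \emph{maximal} if it has an lc place of rank $m+1$ over $0$. It is \emph{ordinary} if $\bM=0$. In the latter case $\Delta=-\frac1\ell\operatorname{div}\theta$ for a rational $\ell$-canonical form $\theta$. If $\ell=2$, we speak of a degenerating \emph{$2$-complement}.
\end{definition}

The coefficient of $Z\times\{0\}$ in $\Delta$ is allowed to be negative. This accounts for degenerations of $Z$ itself.

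\begin{lemma}\label{lem:model}
Let $\Theta$ be a generically klt degenerating complement of $(Z,B)$.
\begin{enumerate}
\item There is a $\QQ$-factorial generalized dlt crepant model $\mathcal Z$ of $\Theta$ that is of Fano type over $C$. Its general fibre is a small modification of $Z$, and all components of its reduced central fibre $E$ are lc places.
\item There is an ordinary degenerating complement with exactly the same lc places as $\Theta$.
\item If $\Theta$ is maximal, then every component of $E$ contains a zero-dimensional stratum, and every divisorial lc place is a limit of lc places of rank $m+1$.
\item If $\Theta$ has finitely many lc places, then it has only one.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a log resolution on which $\bM$ descends. Raise the coefficients of the components of the central fibre to $1$, and raise those of the horizontal exceptional divisors to numbers in~$(0,1)$. Let $N\geqslant0$ be the divisor that we added. Run the MMP for the new generalized pair, that is, an $N$-MMP, first over $Z\times C$ and then over $C$. Both programs terminate by~\cite[Lemma~4.4]{BZ}: the boundary plus the moduli part is relatively big, and the pair becomes generalized klt after subtracting a small multiple of the central fibre.

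By the negativity lemma and Zariski's lemma, the contracted divisors are exactly the components of~$N$. The resulting model $\mathcal Z$ is crepant to $\Theta$. It is of Fano type over $C$ because $-K_{\mathcal Z}$ is big over~$C$. This gives~(1). Note that $(\mathcal Z,B+E)$ is dlt and has the same lc places as $\Theta$.

Next, run a $-(K_{\mathcal Z}+B+E)$-MMP over $C$. It ends with a model $\mathcal Z'$ on which this divisor is semiample. The log discrepancies satisfy
\[
A_\Theta\leqslant A_{(\mathcal Z',B+E)}\leqslant A_{(\mathcal Z,B+E)},
\]
so the three pairs have the same lc places. Adding to $B+E$ a general effective $\QQ$-divisor equivalent to $-(K_{\mathcal Z'}+B+E)$, we obtain~(2).

The minimal lc centres of this ordinary complement on $\mathcal Z$ all have the same dimension by \cite[Theorem~4.40]{Ko}. Any given divisorial lc place can be included in the initial resolution, so~(3) follows. Assertion~(4) holds because $E$ is connected.
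\end{proof}

\begin{theorem}[{\cite[Theorem~4]{FFMP}}]\label{thm:FFMP}
Let $(S,B_S)$ be a projective pair of Fano type whose coefficients have the form $1-\frac1j$. Suppose that there is an lc pair $(S,\Delta)$ of coregularity zero with $\Delta\geqslant B_S$ and $K_S+\Delta\sim_\QQ0$. Then there is such a pair with $2(K_S+\Delta)\sim0$.
\end{theorem}

The next lemma combines this theorem with the construction of special degenerations from~\cite{LX}.

\begin{lemma}\label{lem:two}
Let $Z$ be $\QQ$-factorial of Picard rank one, and let all coefficients of $B$ equal $\half$. Let $\Theta$ be a maximal generically klt degenerating complement of $(Z,B)$. Then $(Z,B)$ has a maximal degenerating $2$-complement. Moreover, it has a common lc place $S$ with $\Theta$ such that $S$ is the only lc place of some third degenerating complement.
\end{lemma}

\begin{proof}
Run a $(K_{\mathcal Z}+B+E)$-MMP over $C$ on the model from Lemma~\ref{lem:model}. Since $Z$ has Picard rank one, it ends with a Mori fibre space $\mathcal Z''\to C$. The reduced central fibre $S$ of $\mathcal Z''$ is irreducible. Hence $(\mathcal Z'',B+S)$ is plt, and $-(K_{\mathcal Z''}+B+S)$ is ample over $C$. Adding a general ample $\QQ$-divisor gives a complement whose only lc place is $S$.

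By Lemma~\ref{lem:model}(2),(3), the log Fano pair $(S,\Diff_S(B))$ satisfies the assumptions of Theorem~\ref{thm:FFMP}. So it has a $2$-complement of coregularity zero. By \cite[Proposition~6.2]{PrSh}, every $2$-complement of $(S,\Diff_S(B))$ is the restriction of a $2$-complement of $(\mathcal Z'',B+S)$ near~$S$. The latter is maximal.
\end{proof}

We also use the following standard facts about an lc pair $(P,\Delta)$ with $\Delta\geqslant0$; see \cite{Am03,Fu,Ko}. Any union of lc centres is seminormal. If $-(K_P+\Delta)$ is ample, then there is a unique minimal lc centre, and it is of Fano type. Passing to the lc threshold, we get the following.

\begin{lemma}\label{lem:centre}
Let a finite group act on a klt Fano variety $P$, and let $\Delta\sim_\QQ-\lambda K_P$ be an effective invariant $\QQ$-divisor with $\lambda\leqslant1$. If $(P,\Delta)$ is not lc, then it is not lc at the general point of some irreducible invariant subvariety of Fano type. \qed
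\end{lemma}

Inversion of adjunction~\cite{Ka} will be used freely. In particular, let $f$ be a germ on $\CC^m$ whose initial form $F$ has degree at most $2m$, and suppose that $(\PP^{m-1},\half F)$ is lc. Then $(\CC^m,\half f)$ is lc at the origin. If $\deg F<2m$, then the origin is not an lc centre.

\section{Cubic surfaces}\label{sec:cubics}

Let $V=\CC^4$. We recall the classical description of the moduli space
\[
M=\PP(\Sym^3V^\vee)/\!\!/\SL(V)
\]
of cubic surfaces; see \cite[\S9.4]{Do} or \cite{DvG}. One has $M=\PP(1,2,3,4,5)$, where the coordinate~$x_i$ is Salmon's invariant of degree $8i$. Surfaces with an Eckardt point form a hypersurface of degree~$25$ in~$M$. Let $B$ be one half of this hypersurface.

Let $T\subset\PP^4$ be the torus with coordinates $\beta_1,\ldots,\beta_5$, and let $e_i$ be the elementary symmetric polynomials in these coordinates. For the cubic in Sylvester form
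\[
\sum\beta_i^{-1}z_i^3=0,\qquad\sum z_i=0,
\]
Salmon's formulas read, after rescaling,
\begin{equation}\label{eq:salmon}
(x_1,\ldots,x_5)=(q,\ e_4,\ e_1e_5,\ e_3e_5,\ e_5^2),\qquad q=e_1^2-4e_2.
\end{equation}
They identify $T/\SG_5$ with the open set $\{x_5\ne0\}\subset M$, and the branch divisor is $2B$. The point $\one=(1:\ldots:1)$ corresponds to the Clebsch cubic.

The form $\Omega^2/e_5^2$ descends to $M$. Since $-2K_M$ has degree $30$, its divisor is $-2B-\{x_5=0\}$. Thus $2$-complements of $(M,B)$ are given by the forms $\Omega^2/\Gamma$, where
\begin{equation}\label{eq:Gamma}
\Gamma=a_1x_5+a_2x_1x_4+a_3x_2x_3+a_4x_1^2x_3+a_5x_1x_2^2+a_6x_1^3x_2+a_7x_1^5.
\end{equation}
Taking $\Gamma=x_1^5$, we see that the hyperplanes $\beta_i=0$ have log discrepancy $1$ with respect to $(M,B)$. Therefore every degenerating complement of $(M,B)$ pulls back to an $\SG_5$-invariant degenerating complement of $(\PP^4,0)$.

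Let $Y$ be the quotient of $\PP(\Sym^3V^\vee)\times\PP(V)$ by $\SL(V)$ with respect to the polarization $\OO(N,1)$, where $N\gg0$. It is a sevenfold with a morphism to $M$ whose general fibre is $\PP^3$. Non-stable cubics form a subset of codimension two, so the general point of each divisor on $Y$ lies over a stable cubic. Over $\{x_5\ne0\}$, the variety $Y$ agrees in codimension one with $(T\times\PP^3)/\SG_5$. Here $\PP^3=\{\sum z_i=0\}$, and the action is free in codimension one. An invariant of bidegree $(20\ell,4\ell)$ gives an $\ell$-canonical form without zeros on $Y$. The value of the cubic at the point is an invariant of bidegree $(1,3)$ that is ample over $M$, so $-K_Y$ is big.

The goal of this section is the following result.

\begin{theorem}\label{thm:Y}
The pair $(Y,0)$ has no maximal generically klt degenerating complement.
\end{theorem}

We start with two lemmas. Denote by $p_j$ the power sums on the standard representation $\CC^{r-1}$ of $\SG_r$.

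\begin{lemma}\label{lem:forms}
Let $r\in\{4,5\}$, and let $F$ be an $\SG_r$-invariant form of degree at most $2r-2$ on $\CC^{r-1}$ that is not divisible by $p_2^3$. Then $(\PP^{r-2},\half F)$ is lc.
\end{lemma}

\begin{proof}
Suppose not, and consider the subvariety given by Lemma~\ref{lem:centre}. It is not a point, since the alternating group has no fixed points. For $r=5$ it is not a rational curve, since $\SG_5$ does not act faithfully on $\PP^1$. So it is a component of $F$ of multiplicity at least $3$. Its degree is then at most $2$, so it is $p_2$.
\end{proof}

Let $q$ be a nondegenerate quadratic form in $r$ variables. We use two kinds of models of $\PP^{r-1}\times C^\circ$ over $C$. One is the product, with central fibre $\PP^{r-1}$. The other is
\[
\{q=t^ju\}\subset\PP(1,\ldots,1,2)\times C,\qquad \deg u=2,\quad j>0.
\]
Its central fibre is a cone $P'$ over the quadric $Q=\{q=0\}\subset\PP^{r-1}$.

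\begin{lemma}\label{lem:limit}
Let $P$ be the central fibre of one of these models. Consider a maximal degenerating $2$-complement given on this model by a form $\Gamma$ of degree $2r$, normalized so that $\Gamma_0=\Gamma|_P\neq0$. If $(P,\half\Gamma_0)$ is lc, then it has a zero-dimensional lc centre. There are at most $r$ such centres other than the vertex of $P'$.
\end{lemma}

\begin{proof}
By inversion of adjunction, the total space with the boundary $P+\half\Gamma$ is lc, so it is crepant to the given complement. An lc place of maximal rank is centred at a point of $P$. By inversion of adjunction again, this point is an lc centre of $(P,\half\Gamma_0)$.

The affine cone over $(P,\half\Gamma_0)$ is lc. The cones over the zero-dimensional centres other than the vertex are smooth curves, and their tangent lines at the origin lie in $\CC^r$. Their union is seminormal, so these tangent lines are linearly independent.
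\end{proof}

\begin{proposition}\label{prop:P3}
There is no $\SG_5$-invariant maximal generically klt degenerating complement of $(\PP^3,0)$.
\end{proposition}

\begin{proof}
Suppose that there is one. Apply Lemma~\ref{lem:two} to $\PP^3/\SG_5$ with one half of the branch divisor. We get a maximal degenerating $2$-complement given by an invariant octic $\Gamma$. Every $\SG_5$-orbit in~$\PP^3$ has at least five points. So by Lemmas~\ref{lem:forms} and~\ref{lem:limit} the reduction $\Gamma_0$ is divisible by $p_2^3$, that is, it is proportional to $p_2^4$. The form $\Gamma$ itself is not, because the complement is lc.

After a base change and a substitution $p_2=t^ju$ with suitable $j$, the reduction becomes
\[
\Gamma_0=u^4+b_1p_4u^2+b_2p_3^2u+b_3p_4^2+b_4p_3p_5\neq u^4 .
\]
This divisor on $P'$ misses the vertex. It has no component of multiplicity at least $3$. Indeed, a triple root $u$ would be an invariant section of $\OO_Q(2)$, hence zero. As in Lemma~\ref{lem:forms}, we conclude that $(P',\half\Gamma_0)$ is lc. All orbits in $P'$ except the vertex have at least five points, which contradicts Lemma~\ref{lem:limit}.
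\end{proof}

\begin{proposition}\label{prop:M}
Suppose that a form \eqref{eq:Gamma} with coefficients in $\OO_C$ and with $\Gamma|_{t=0}\ne0$ gives a maximal degenerating $2$-complement of $(M,B)$. Then $\Gamma|_{t=0}$ is proportional to $x_5$.
\end{proposition}

\begin{proof}
Suppose not, and pull the complement back to $\PP^4$. If $\Gamma|_{t=0}$ is not divisible by $x_1^3$, set $P=\PP^4$. Otherwise we use the fact that $\Gamma$ itself is not divisible by $x_1^3$. After a base change, we can substitute $q=t^ju$ so that the new reduction contains both a monomial of degree at least~$3$ in $u$ and a monomial of degree at most~$2$ in $u$. In this case we set $P=P'$ and write $x_1$ for~$u$.

In both cases the reduction $\Gamma_0$ has the form \eqref{eq:Gamma} with constant coefficients. It is neither divisible by $x_1^3$ nor proportional to $x_5$, and $(a_6,a_7)\ne0$ if $P=P'$. In both cases the functions $x_i$ identify the quotient of $P\setminus\{e_5=0\}$ by $\SG_5$ with $\{x_5\neq0\}\subset M$. We will show that $(P,\half\Gamma_0)$ is lc and has no zero-dimensional lc centres, in contradiction with Lemma~\ref{lem:limit}.

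\smallskip
\emph{Step 1. Local formulas.} Consider a point $p_s=(s:1:1:1:1)\in\PP^4$ and the slice through it given by $\beta_1=s$ and $\beta_2+\ldots+\beta_5=4$. The slice is the standard representation of $\SG_4$. Define its basic invariants $b_2,b_3,b_4$ by
\[
\prod_{i\geqslant2}(\tau+1-\beta_i)=\tau^4+b_2\tau^2+b_3\tau+b_4 .
\]
On the slice we have
\begin{gather*}
e_1=s+4,\qquad q=s^2-8s-8-4b_2,\qquad e_5=s(1+b_2-b_3+b_4),\\
e_4=4s+1+(2s+1)b_2-(s+1)b_3+b_4 .
\end{gather*}
At a point $p$ with $x_1\ne0$, let $\xi$ and $\xi'$ be the functions $x_2/x_1^2$ and $x_3/x_1^3$ minus their values at~$p$. At $p=p_s$ we find
\begin{equation}\label{eq:derivatives}
\frac{\partial\xi}{\partial s}=-\frac{4(3s-4)(s-1)}{q^3},\qquad
\frac{\partial\xi}{\partial b_2}=\frac{s(2s^2-15s+8)}{q^3},\qquad
\frac{\partial(\xi,\xi')}{\partial(b_3,b_4)}=-\frac{s^2(s+4)}{q^5}.
\end{equation}
If the hypersurface $\Gamma_0\subset M$ is singular at a point with $x_1\neq0$, then $a_1=a_2=0$ and
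\begin{equation}\label{eq:factor}
\Gamma_0/x_1^5=\xi\eta,\qquad\eta=a_5\xi+a_3\xi'.
\end{equation}
Let $s\in\{1,\frac43\}$. By \eqref{eq:derivatives}, the initial form of $\xi$ on the slice is proportional to $p_2$, and that of $\eta$ is proportional to $p_2$, to $p_3$, or to $p_4+\lambda p_2^2$ for some $\lambda$.

\smallskip
\emph{Step 2. The fixed point.} The only point of $P$ fixed by the alternating group is $\one$ or the vertex. We claim that the pair is lc there and that this point is not an lc centre.

If $\Gamma_0\subset M$ is not singular at the image of $\one$, then the initial form of $\Gamma_0$ at $\one$ has degree at most $5$. Otherwise, by Step~1 it has degree at most $6$ and is not proportional to $p_2^3$. In both cases Lemma~\ref{lem:forms} applies.

If $a_7\neq0$, then $\Gamma_0$ misses the vertex. Otherwise its initial form on the affine cone over $Q$ is $a_6e_4$. Since $-K_Q-\half e_4$ is ample, it is enough to check that $(Q,\half e_4)$ is lc. We use the following observation.

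\smallskip
$(*)$ \emph{A general point of an irreducible $\SG_5$-invariant subvariety of positive dimension in $P$ or $Q$ has trivial stabilizer and satisfies $e_5\ne0$.}

\smallskip
Indeed, the generic stabilizer is a normal subgroup that does not contain the alternating group. Also, an invariant subvariety contained in one of the hyperplanes $\beta_i=0$ is contained in all of them. At a point of $Q$ as in $(*)$, the divisor $e_4=x_2$ is smooth. So the claim follows from Lemma~\ref{lem:centre}.

\smallskip
\emph{Step 3. The pair is lc.} Otherwise, by Lemma~\ref{lem:centre}, Step~2, and $(*)$, the pair $(\CC^5,\half\Gamma_0)$ in the coordinates $x_1,\ldots,x_5$ is not lc. Choose general positive weights for which the weight of $x_1$ is much larger than the others. All exponents of the initial monomial of $\Gamma_0$ are then at most $2$. By semicontinuity of the lc threshold, $(\CC^5,\half\Gamma_0)$ is lc, a contradiction.

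\smallskip
By Lemma~\ref{lem:limit} and Step~2, it remains to show that a point $p$ with stabilizer $\SG_4$ is not an lc centre. For this it is enough to find a smooth hypersurface through $p$ on which $\half\Gamma_0$ restricts to an lc divisor. By Lemma~\ref{lem:forms}, an invariant hypersurface will do if the restriction of $\Gamma_0$ has order at most $6$ and its initial form is not proportional to $p_2^3$. Similarly, suppose that locally $\Gamma_0=\xi\eta$, where $\{\xi=0\}$ is smooth and invariant. Then $p$ is not an lc centre if $\eta$ has order at most $4$ on $\{\xi=0\}$, or if $\eta/\xi$ is a unit.

\smallskip
\emph{Step 4. Points with stabilizer $\SG_4$ and $e_5\ne0$.} Locally $P$ is the product of a line and the standard representation of $\SG_4$. If $\Gamma_0\subset M$ is not singular at the image of $p$, then either $\Gamma_0\subset P$ is not singular at $p$, or its restriction to the second factor has order at most $4$. So assume that $\Gamma_0\subset M$ is singular there.

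Suppose that $x_1(p)\neq0$, so that \eqref{eq:factor} holds. The hypersurface $\{\xi=0\}\subset P$ is smooth at $p$ unless $p=p_{4/3}$. For $P=\PP^4$ this follows from \eqref{eq:derivatives}. For $P=P'$ it holds because $e_4$ does not vanish at the points $p_s\in Q$. In the smooth case either $a_3=0$, or $\eta$ has order at most $4$ on $\{\xi=0\}$, and we are done. For $p=p_{4/3}$ we restrict to the slice and use Step~1.

Suppose that $x_1(p)=0$. Then $s^2-8s-8=0$, so $x_2x_3\neq0$ at $p$. Singularity of $\Gamma_0$ forces $a_1=a_3=0$. Thus $\Gamma_0=x_1\eta$, and $\{x_1=0\}\subset P$ is smooth. If $(a_2,a_5)\ne0$, then $\eta$ restricts to $a_2x_4+a_5x_2^2$, which has order at most $4$. Otherwise $a_4\ne0$, and $\eta/x_1$ is a unit.

\smallskip
\emph{Step 5. Points with stabilizer $\SG_4$ and $e_5=0$.} Such points exist only for $P=\PP^4$. They are $p_0$ and $(1:0:0:0:0)$.

On the slice $\beta_1=0$ through $p_0$, the form $\Gamma_0$ restricts to $q(a_5e_4^2+a_6q^2e_4+a_7q^4)$. If this is nonzero, then by Step~1 its initial form is at most the square of $p_2$ or of $p_3$. If it is zero, then $\Gamma_0=e_5\eta$, and $\eta$ restricts to
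\[
a_2q(4+2b_2-b_3)+4a_3(1+b_2-b_3+b_4)+4a_4q^2,\qquad q=-8-4b_2 .
\]
Since $(a_2,a_3,a_4)\ne0$, this function has order at most $4$.

At $(1:0:0:0:0)$, let $E_i$ be the elementary symmetric polynomials in $\beta_2,\ldots,\beta_5$. The initial form of $\Gamma_0$ is the first nonzero form in the list
\[
a_7,\qquad a_6E_3,\qquad a_4E_4,\qquad a_5E_3^2+a_2E_2E_4,\qquad a_3E_3E_4 .
\]
It has degree at most $2$ in each variable, so one half of it is lc. Its total degree is less than $8$, so the point is not an lc centre.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Y}]
Suppose that such a complement exists. By Lemma~\ref{lem:model}(2), we may assume that it is given by an $\ell$-canonical form $\theta$, with $\ell$ sufficiently divisible. Its pull-back to $T\times\PP^3\times C$ is
\[
\theta=\frac{(d\log\beta\wedge\Omega\wedge d\log t)^{\ell}}{\Psi(\beta,z,t)},
\]
where $d\log\beta$ is the invariant volume form on $T$. Here $\Psi$ is an $\SG_5$-invariant form of degree $4\ell$ in $z$ whose coefficients are regular on $T\times C^\circ$.

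We may also assume that $(\PP^3,\frac1\ell\Psi(\one,z,t))$ is klt for $t\neq0$. Indeed, the Hessian $H$ of the Clebsch cubic $f$ has only nodes \cite[\S1]{DvG}. So $(1-3\varepsilon)H+4\varepsilon f$ is klt for small $\varepsilon>0$. After multiplication by a power of $x_5$, this divisor comes from an invariant $\Psi'$ of bidegree $(20\ell,4\ell)$. Replacing $\Psi$ by $\Psi+\lambda t^N\Psi'$, with $N\gg0$ and $\lambda$ general, does not change the lc places.

By the canonical bundle formula~\cite{Am04}, the form $\theta$ induces a generically klt degenerating complement $\Theta$ of $(M,B)$. Its log discrepancy at a valuation $w$ is the minimum of $A_\theta(v)$ over the extensions $v$ of $w$. A valuation of rank $8$ on $Y\times C$ restricts to one of rank $5$ on $M\times C$, so $\Theta$ is maximal. We use the same letter for its pull-back to $\PP^4\times C$. Let $A_0$ be the log discrepancy of the form $d\log\beta\wedge d\log t$. We normalize valuations by $w(t)=1$.

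\smallskip
\emph{Step 1. There is $\varepsilon>0$ such that a valuation $w$ with $|w(\beta_i/\beta_j)|<\varepsilon$ for all $i,j$ is an lc place of $\Theta$ if and only if it is monomial in $\beta$ and $t$.}

Take the $2$-complement and the lc place $S$ from Lemma~\ref{lem:two}. By Lemma~\ref{lem:model}(4), applied to the pull-back of the third complement, $S$ has a unique extension to $\PP^4\times C$. The centre of this extension is irreducible and $\SG_5$-invariant, so it is not contained in $\{e_5=0\}$. By Proposition~\ref{prop:M}, the only lc place of the $2$-complement with such a centre is $\PP^4\times\{0\}$. Hence $S=M\times\{0\}$.

Let $\theta'$ be an ordinary complement with the same lc places as $\Theta$. It restricts to a log Calabi--Yau pair $(M,\Delta_0)$ of coregularity zero, with $\Delta_0\geqslant B$. Apply Theorem~\ref{thm:FFMP} to a dlt modification of $(M,\Delta_0)$, with the boundary obtained from $B$ by giving all lc places the coefficient $\frac23$. We obtain a $2$-complement of $(M,B)$ whose lc places include those of $\Delta_0$. By Proposition~\ref{prop:M}, applied to a constant family, it is given by $x_5$.

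Thus the pull-back of $\Delta_0$ to $\PP^4$ has a monomial lc place of rank $4$. If this pull-back is $\frac1jG$, where $\deg G=5j$, then $e_5^j$ is a vertex of the Newton polytope of $G$. This polytope is $\SG_5$-invariant, so it is a point. Therefore $\theta'$ is given by a form congruent to $e_5^j$ modulo $t$, and $A_{\theta'}(w)=A_0(w)$ whenever all $w(\beta_i/\beta_j)$ are small.

\smallskip
\emph{Step 2. One has $A_\Theta(w)=A_0(w)$ for every divisorial valuation $w$ centred at $(\one,0)$.}

For $a\in\QQ^4$, let $w_a$ be the monomial valuation with $w_a(\beta_i/\beta_5)=a_i$. Consider the finite set consisting of $w$, of $w_0$, and of the valuations $w_{\pm a}$, where $a$ runs over a basis of short vectors. Take a resolution on which they are divisors and on which the moduli part of $\Theta$ descends. Add to the moduli part a small ample divisor that is a combination of exceptional divisors and a coordinate hyperplane, and replace the sum by a general effective $\QQ$-divisor. In this way we get Laurent polynomials $G_j$ in $\beta$, with coefficients in $\OO(C^\circ)$, and positive integers $\ell_j$ such that
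\[
w'(G_j)/\ell_j\longrightarrow A_0(w')-A_\Theta(w')
\]
for every $w'$ in our finite set.

By Step~1, the limit is zero for $w_0$ and $w_{\pm a}$. So $w_0(G_j)=o(\ell_j)$, and the Newton polytope of the reduction of $t^{-w_0(G_j)}G_j$ modulo $t$ has diameter $o(\ell_j)$. Hence $t^{-w_0(G_j)}G_j$ has multiplicity $o(\ell_j)$ at $(\one,0)$. Izumi's inequality gives $w(G_j)=o(\ell_j)$, as required.

It follows that the pair defined by $\theta$ remains lc over $(\one,0)$ after adding the four divisors $\beta_i=\beta_5$. By adjunction, the form
\[
\theta_\one=(\Omega\wedge d\log t)^\ell/\Psi(\one,z,t)
\]
defines an lc pair on $\PP^3\times C$, which is klt over $C^\circ$.

\smallskip
\emph{Step 3. The form $\theta_\one$ is maximal.} Set
\[
\rho(\beta,t)=\int_{\PP^3}|\Psi(\beta,z,t)|^{-2/\ell}\,|\Omega|^2,\qquad L=\log|t|^{-1}.
\]
The function $-\log\rho$ is plurisubharmonic in $\beta$ by~\cite{BP}.

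The form $\theta$ has a divisorial lc place over $w_0$. By Lemma~\ref{lem:model}(3), near it there is an open $7$-simplex of lc places. By Step~1 they restrict to monomial valuations, and these fill an open subset of $\RR^4$. Choose a general rational point $a$ of this subset. After a base change it is integral, and we put $\beta=\zeta t^a$ with $\zeta\in T$.

The lc places over $w_a$ contain a $3$-simplex. Thus on a suitable log resolution there are four vertical lc places whose intersection dominates the torus with coordinates $\zeta$. Integrating near a general point of this intersection, we get
\[
-\log\rho(\zeta t^a,t)\leqslant-3\log L+O(1)
\]
locally uniformly for $\zeta$ in a dense Zariski open subset of $T$. By the maximum principle, this holds locally uniformly on all of $T$.

The maximum of $-\log\rho(\beta,t)$ over the compact torus $\log|\beta|=x$ is a convex $\SG_5$-invariant function of $x\in\RR^4$. So it is smallest at $x=0$. Hence $\rho(\one,t)\geqslant\mathrm{const}\cdot L^3$ with a positive constant. On the other hand, if at most $j$ lc places of $\theta_\one$ meet at any point of a log resolution, then $\rho(\one,t)=O(L^{j-1})$; see~\cite{BJ}. Therefore $\theta_\one$ is maximal. This contradicts Proposition~\ref{prop:P3}.
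\end{proof}

\section{Hodge structures}\label{sec:hodge}

All variations of Hodge structure below are polarizable and have an integral structure. A variation of weight $\kappa$ is \emph{effective} if $F^{\kappa+1}=0$. A rational section $\omega$ of a Hodge bundle has a rational \emph{order} along each prime divisor $\{x=0\}$. It is defined by the property that the Hodge norm of $\omega$ is $|x|^{\ord\omega}$, up to powers of $\log|x|$, near a general point of the divisor.

Let $\VV$ be an effective variation of weight $\kappa$ on a dense open subset of a smooth projective variety $Z$ of dimension $m$. Then $\IH^m(Z,\VV)$ is an effective Hodge structure of weight $m+\kappa$. Its piece $F^{m+\kappa}$ is the space of square integrable holomorphic $m$-forms with values in $F^\kappa\VV$, and the Hodge norm on this piece is the $L^2$-norm \cite{CKS87,KK,Sa91}.

\begin{proposition}\label{prop:norms}
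Let $\VV$ be an effective variation of weight $\kappa$ on a dense open subset of $Z\times C$. Suppose that the monodromy of $\IH^m(Z,\VV_t)$ around $0$ has a Jordan block of size $m+\kappa+1$.
\begin{enumerate}
\item In any dense open subset of $Z\times C$ there is a curve along which $\VV$ has a local monodromy with a Jordan block of size $\kappa+1$.
\item Suppose that $F^\kappa\VV$ has rank one, and let $\bM$ be the nef b-divisor given by its canonical extensions. Then there is a rational relative $m$-form $\eta$ with values in $F^\kappa\VV$ such that the generalized pair
\[
\bigl(Z\times C,\ -\operatorname{div}(\eta\wedge d\log t),\ \bM\bigr)
\]
is generalized lc, is generalized klt over $C^\circ$, and has an lc place of rank $m+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set $L=\log|t|^{-1}$. After a base change the monodromy is unipotent. By Schmid's norm estimates, there is an algebraic section $\eta$ of $F^{m+\kappa}\IH^m$ with $\|\eta_t\|^2\asymp L^{m+\kappa}$.

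Pass to a generically finite cover of $Z\times C$ on which the local monodromies of $\VV$ are unipotent. Resolve it so that near each point of the central fibre
\[
\eta\wedge d\log t=\prod_{i\leqslant r}x_i^{a_i}\cdot\bigwedge_{i\leqslant r}d\log x_i\wedge\bigwedge_{i>r}dx_i\otimes e.
\]
Here $\{x_1\cdots x_r=0\}$ contains the central fibre and the singularities of $\VV$, and $e$ is a nowhere vanishing section of the canonical extension of $F^\kappa\VV$. The norm of $e$ is bounded below near a general point of each boundary divisor. Since $\eta_t$ is square integrable, $a_i>0$ for the horizontal divisors. Since $\|\eta_t\|$ grows logarithmically, $a_i\geqslant0$ for the vertical ones.

Let $j$ be the number of zeros among the $a_i$. Let $\nu+1$ be the size of the largest Jordan block of the product of the $r$ local monodromies. By~\cite[\S5]{CKS86}, one has $\|e\|^2=O(\max_i|\log|x_i||^\nu)$. So our chart contributes $O(L^{j-1+\nu})$ to $\|\eta_t\|^2$. But $j\leqslant m+1$ and $\nu\leqslant\kappa$. Hence both are equalities at some point.

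A general curve through this point proves~(1). In the situation of~(2), the $a_i$ are the generalized log discrepancies, and $\bM$ is nef by the Fujita--Kawamata theorem (cf.~\cite{Am04}). This proves~(2).
\end{proof}

The next lemma will show that the boundary in Proposition~\ref{prop:norms}(2) is effective in our situation. It is a relative form of the comparison between the Hodge and pole order filtrations~\cite{DD}.

Let $y_0,\ldots,y_m$ be variables of positive weights $w_0,\ldots,w_m$, and suppose that $\sum w_j=c\delta$ for positive integers $c$ and $\delta$. Let $F_\lambda(y)$ be a nonzero family of weighted homogeneous polynomials of degree $\delta$, parametrized by a smooth variety $\Lambda$. Substituting $y_j=\hat y_j^{w_j}$, we get hypersurfaces $H_\lambda\subset\PP^m$ that are invariant under the group $\mu=\prod\mu_{w_j}$. Let
\[
\omega\in H^m(\PP^m\setminus H_\lambda)^\mu
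\]
be the class of the contraction of $dy_0\wedge\ldots\wedge dy_m/F_\lambda^c$ with the Euler vector field.

\begin{lemma}\label{lem:pole}
Let $\VV$ be a variation of Hodge structure on a dense open subset of $\Lambda$ that is a subquotient of the Tate twist $H^m(\PP^m\setminus H_\lambda)^\mu(c)$. Set $\kappa=m+1-2c$. Then $F^{\kappa+1}\VV=0$. If $F^\kappa\VV\neq0$, then it is generically spanned by $\omega$, and $\ord\omega\leqslant0$ along every prime divisor of~$\Lambda$.
\end{lemma}

\begin{proof}
Let $H=\operatorname{div}F\subset\Lambda\times\PP^m$. Let $\mathcal N$ be the $\mu$-invariant part of the middle direct image to $\Lambda$ of the mixed Hodge module $\OO(*H)$; see~\cite{Sa90}. At a general point its fibre is $H^m(\PP^m\setminus H_\lambda)^\mu$, with $F_k=F^{m-k}$.

We have $F_{-1}\OO(*H)=0$ and $F_k\OO(*H)\subset\OO((k+1)H)$ by \cite[Proposition~0.9]{Sa93}. Positive twists of the sheaves $\Omega^j_{\PP^m}$ have no higher cohomology. Computing the direct image with the relative de Rham complex, we see that $F_k\mathcal N$ consists of classes of invariant relative $m$-forms with denominator $F^{k+1}$. The numerator of such a form is a polynomial in $y$ of degree $(k+1-c)\delta$. Hence
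\[
F_{c-2}\mathcal N=0,\qquad F_{c-1}\mathcal N\subset\OO_\Lambda\cdot\omega .
\]
This proves everything except the last assertion.

Up to the twist, $\IC(\VV)$ is a subquotient of $\mathcal N$. If $F^\kappa\VV\ne0$, then by strictness the lowest Hodge piece of $\IC(\VV)$ is a nonzero subsheaf of $\OO_\Lambda\cdot\omega$. Near a general point of a divisor $\{x=0\}$, this piece consists of all sections of $F^\kappa\VV$ of order greater than $-1$; see~\cite{Sa91}. It does not contain $\omega/x$, so $\ord\omega\leqslant0$.
\end{proof}

\section{Zero loci in Kronecker moduli spaces}\label{sec:kronecker}

Let $U=\CC^3$ and $V=\CC^4$. The group $G=(\GL(U)\times\GL(V))/\{(\lambda,\lambda^{-1})\}$ acts on the space $A=U\otimes V\otimes\CC^n$. Its character group is generated by $\chi=(\det U)^4\otimes(\det V)^3$. The moduli space of Kronecker modules
\[
R=R_n=A/\!\!/_\chi G
\]
is a smooth projective variety of dimension $12n-24$, and $G$ acts freely on the semistable locus~\cite{Dr}. The group $\Pic(R)$ is generated by the ample bundle $\OO(1)$ associated with $\chi$, and $-K_R=\OO(n)$. We denote a representation $F$ of $G$ and the associated bundle by the same letter. Counting subrepresentations shows that the unstable locus has codimension at least $3n-6$. Hence sections of $F$ are equivariant polynomial maps $A\to F$, and
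\begin{equation}\label{eq:vanishing}
H^j(R,F)=0\qquad\text{for }0<j<3n-7 .
\end{equation}

Consider the representations
\begin{gather*}
F_0=\mathfrak{sl}(U),\qquad F_1=\Sym^5U\otimes(\det U)^{-2}\otimes\Sym^3V\otimes(\det V)^{-1},\\
F_2=\Sym^4U^\vee\otimes\det U\otimes V^\vee .
\end{gather*}
Their dimensions are $8$, $420$, and $60$, and their determinants are $1$, $\chi^{-35}$, and $\chi^{-5}$.

Every subscheme of length two in $R_n$ lies in a copy of $R_{24}$, and sections extend from $R_{24}$ to~$R_n$. So the bounds for very ampleness of $\OO(j)$ and for global generation of the bundles $F_a(j)$ do not depend on $n\geqslant24$. Thus there is $\nu>0$, independent of $n$, such that for $j\geqslant\nu$ all these bundles are very ample and generate $3$-jets at every point. Choose integers $0\leqslant r\leqslant11$ and $\nu\leqslant i<k$, and set
\[
E'=(F_0\oplus F_1\oplus F_2)(k)\oplus\OO(\nu)^{\oplus r},\qquad E=E'\oplus\OO(i),\qquad n=488k-40+r\nu+i .
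\]
Then $\det E=\det A$. Let $c=489+r$ be the rank of $E$.

Let $X$ be a smooth zero locus, of the expected dimension, of a section of $E'$. Let $D$ be such a zero locus of a section of $E$, and set $d=\dim D=\dim R-c$.

\begin{lemma}\label{lem:X}
The variety $X$ is Fano, $\Pic(X)\cong\ZZ$, and $-K_X=\OO_X(i)$ is very ample. The variety~$D$ is simply connected, with $K_D\sim0$, $\Pic(D)\cong\ZZ$, and $h^{j,0}(D)=0$ for $0<j<d$. Small deformations of $X$ and $D$ are again zero loci of sections of $E'$ and $E$, respectively. Every anticanonical divisor on $X$ is a zero locus of a section of $E$. All sufficiently large integers occur as $\dim X$.
\end{lemma}

\begin{proof}
The first two assertions follow from adjunction and the Lefschetz theorem for ample vector bundles \cite[Theorem~7.1.1]{La}. The tangent bundle $T_R$ is the quotient of the bundle $A$ by the bundle $\operatorname{Lie}G$. The Koszul complex and \eqref{eq:vanishing} show that $H^1(X,T_R|_X)=0$, and that sections of $E'|_X$ and $\OO_X(i)$ extend to $R$. So the Kodaira--Spencer map of the family of zero loci is surjective. The same argument applies to~$D$. Finally, $\dim X=12n-512-r$, and for each $r$ all large values of $n$ occur.
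\end{proof}

Put $S=H^0(R,E)$, and embed $P=\PP_R(E^\vee)$ in $\PP(S^\vee)$. One has $\dim P=d+2c-1$. A section $s\in S$ defines the hyperplane section $P_s\subset P$ with the equation
\[
W_s(x,p)=\langle p,s(x)\rangle=0,\qquad (x,p)\in A\oplus E^\vee .
\]
The fibres of $P_s\to R$ are $\PP^{c-1}$ over the zero locus $D_s$, and $\PP^{c-2}$ elsewhere. So $H^d(D_s)$ is a direct summand of the middle cohomology of $P_s$.

We now construct the fibration. Consider the linear subspace of $A\oplus E^\vee$ where the component of $p$ in $F_0(k)^\vee$ is a diagonal traceless matrix $h$. It is preserved by the group
\[
G'=T_U\times\SL(V)\times\CC^*,
\]
where $T_U\subset\GL(U)$ is the diagonal torus and $\CC^*$ rescales $p$. Since a general matrix is diagonalizable, the quotient of this subspace by $G'$ is generically finite over $P$.

Let $\delta=80k$. Let $\gamma\subset G'$ be the one-parameter subgroup that has weights $(8,7,5)$ on $U$ and weight $\delta$ in the last factor. Its weights on $A$ are positive, and its weight on $\OO(j)^\vee$ is $\delta-80j$. It fixes $h$. Its weights on $F_1(k)^\vee$ and $F_2(k)^\vee$ are, respectively,
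\[
40-(8\alpha_1+7\alpha_2+5\alpha_3)\ \text{ with }|\alpha|=5,\qquad (8\alpha_1+7\alpha_2+5\alpha_3)-20\ \text{ with }|\alpha|=4,
\]
where $\alpha_j\geqslant0$. These numbers are positive, except for $\alpha=(5,0,0)$ and $\alpha=(0,0,4)$, respectively. The corresponding components of weight zero are a cubic form $f\in\Sym^3V^\vee$ and a vector $z\in V$.

Denote all coordinates on our subspace other than $(h,f,z)$ by $y_0,\ldots,y_m$, and their weights by $w_j>0$. Since $\det E=\det A$, and the weights on $F_0(k)^\vee$ sum to zero, we have
\begin{equation}\label{eq:count}
\sum w_j=c\delta,\qquad m+1=12n+c-32=d+2c-8 .
\end{equation}
For fixed $(h,f,z,s)$, the function $W_s$ is a weighted homogeneous polynomial of degree $\delta$ in $y$. So we are in the setting of Lemma~\ref{lem:pole}, with $\kappa=d-8$.

Let $G''\subset G'$ be the subgroup that acts trivially on $h$. The characters $(-3,2,2)$ and $(-1,-1,3)$ of $T_U$ are linearly independent. Hence $G''$ acts on $(f,z)$ through $\SL(V)$ and arbitrary rescalings of $f$ and of~$z$. The equality $\det E=\det A$ also shows that
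\begin{equation}\label{eq:invariance}
df\wedge dz\wedge dy/W_s^c\quad\text{is $G''$-invariant}.
\end{equation}

Let $\widetilde Y$ be a resolution of $Y$, and set $\Sigma=\PP^1\times\widetilde Y$. Sending a point of our subspace to $([h],[f,z])$ and to its image in $P$, we get an irreducible closed subvariety $Z\subset\Sigma\times P$. It is generically finite over~$P$. Its general fibre $Z_b$ over $b\in\Sigma$ has dimension $m$. It is the image of the weighted projective space $\PP(w_0,\ldots,w_m)$, and hence of $\PP^m$, under a generically finite map.

\begin{proposition}\label{prop:fibration}
There is a variation of Hodge structure $\VV$ of weight $d-8$ on a dense open subset of $\Sigma\times\PP(S)$ with the following properties.
\begin{enumerate}
\item Over a dense open subset of $\PP(S)$, the vanishing cohomology of $P_s$ is a direct summand of the local system $\IH^8(\Sigma,\VV_s)$.
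\item The pull-back of $\VV$ to the space of quadruples $(h,f,z,s)$ is generically a subquotient of $H^m(\PP^m\setminus\{W_s=0\})^\mu(c)$, compatibly with the action of $G''$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the Radon transform from $\Sigma\times\PP(S^\vee)$ to $\Sigma\times\PP(S)$, relative to $\Sigma$. Modulo complexes pulled back from $\Sigma$, it is exact and induces an equivalence between the categories of perverse sheaves \cite{Br}, \cite[Chapter~IV]{KW}. By the decomposition theorem, the transform of $\IC_Z$ is therefore the sum of a simple perverse sheaf $\mathcal K$ and of complexes pulled back from $\Sigma$.

The direct image of $\IC_Z$ to $P$ contains $\IC_P$ as a summand. The nonconstant summand of the Radon transform of $\IC_P$ is generically the vanishing cohomology of $P_s$. So this vanishing cohomology is a summand of the middle direct image of $\mathcal K$ to $\PP(S)$.

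For general $(b,s)$, the stalk of $\mathcal K$ is the orthogonal complement in $\IH^{m-1}(Z_b\cap P_s)$ to the image of $\IH^{m-1}(Z_b)$. Let $\VV$ be the twist of this variation by $(c-1)$. To prove~(1), it remains to show that $\VV\ne0$, since then $\mathcal K=\IC(\VV)$.

Choose a dense open subset $Z_b^\circ\subset Z_b$, independent of $s$, that is smooth over $R$ and has a finite \'etale cover by a $\mu$-invariant open subset of $\PP^m$. Call an $(m-1)$-cycle in $Z_b^\circ\cap P_s$ \emph{vanishing} if it bounds in $Z_b^\circ$. The classes of vanishing cycles lie in $\VV$.

Take a point of $Z_b^\circ$, and local coordinates $\xi_j$ at its image in $R$. Choose a frame of $E$ such that the point is $(1:0:\ldots:0)$, and such that $p_2,\ldots,p_{c-8}$ together with the $\xi_j$ are local coordinates on $Z_b$ in the chart $p_1=1$. There is a section $s$ with the $3$-jet
\[
\Bigl(\xi_1^3+\sum_{j>c-8}\xi_j^2,\ \xi_2,\ldots,\xi_{c-8},\ 0,\ldots,0\Bigr).
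\]
Then $Z_b\cap P_s$ has a singularity of type $A_2$ at our point. So for a nearby general $s$ there are two vanishing cycles with nonzero intersection number. Hence $\VV\neq0$. Moreover, $\VV$ is irreducible, so it is spanned by vanishing cycles.

Let $H^\circ\subset H=\{W_s=0\}\subset\PP^m$ be the \'etale cover of $Z_b^\circ\cap P_s$. The intersection form on $\VV$ is nondegenerate, so the restriction map from $\VV$ to $H^{m-1}(H^\circ)(c-1)$ is injective. The preimage of a vanishing cycle is a $\mu$-invariant cycle that bounds a chain in $\PP^m$. The averaged chain gives a class in $H_m(\PP^m,H)^\mu=H^m(\PP^m\setminus H)^\mu$ whose residue on $H^\circ$ is Poincar\'e dual to the cycle. Thus $\VV$ lies in the image of the residue map, which proves~(2).
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:cy}}\label{sec:proofs}

We keep the notation of \S\ref{sec:kronecker}.

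\begin{proof}[Proof of Theorem~\ref{thm:cy}]
In view of Lemma~\ref{lem:X}, we have to show that $D$ has no maximal degeneration. Suppose that it has one. By Lemma~\ref{lem:X}, the fibres close to $D$ are zero loci of sections of $E$. The scheme of isomorphisms between polarized varieties is of finite type. So after a base change the family has the form $D_{s(t)}$ for a morphism $s\colon C\to\PP(S)$. The local monodromy at $0$ depends only on a finite jet of~$s$. Hence we may assume that $s(C)$ meets any given dense open subset of $\PP(S)$.

The vanishing cohomology of $P_{s(t)}$ has a Jordan block of size $d+1$. By Proposition~\ref{prop:fibration}(1), so does $\IH^8(\Sigma,\VV_{s(t)})$. The variation $\VV$ is effective by Proposition~\ref{prop:fibration}(2), Lemma~\ref{lem:pole}, and~\eqref{eq:count}.

Let $\VV'=\IH^7(\widetilde Y,\VV)$. This is an effective variation of weight $d-1$ on an open subset of $\PP^1\times C$. By the decomposition theorem, $\IH^1(\PP^1,\VV'_t)$ is a summand of $\IH^8(\Sigma,\VV_{s(t)})$. It accounts for the whole piece $F^d$, because in both cases this piece is the space of square integrable holomorphic $8$-forms with values in $F^{d-8}\VV$. The complementary summand has $F^d=0$, so it has no Jordan block of size $d+1$. Thus such a block occurs in $\IH^1(\PP^1,\VV'_t)$.

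Apply Proposition~\ref{prop:norms}(1) to $\VV'$. We get a new pointed curve, still denoted by $(C,0)$, and functions $h(t)$ and $s(t)$ on it such that $\IH^7(\widetilde Y,\VV_{h(t),s(t)})$ has a Jordan block of size
\[
d=7+(d-8)+1 .
\]
In particular, $F^{d-8}\VV\ne0$. By Lemma~\ref{lem:pole}, it has rank one and is spanned by $\omega$. Proposition~\ref{prop:norms}(2) now gives a form $\eta$ and a generalized pair $(Y\times C,\Delta,\bM)$. This pair has all the properties of a maximal generically klt degenerating complement of $(Y,0)$, except possibly that $\Delta\geqslant0$ over~$C^\circ$. Let us check this remaining property.

Let $\Lambda$ be the space of triples $(f,z,t)$ with $t\in C^\circ$. The group $\SL(V)\times(\CC^*)^2$ acts with finite stabilizers on the open subset where $f$ is stable and $z\neq0$. The complement of this subset has codimension at least two. Contracting $df\wedge dz$ with a basis of the Lie algebra, we obtain a $7$-form $\sigma$ that restricts to a volume form on every slice transversal to the orbits. The pull-back of $\eta$ to $\Lambda$ equals
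\[
g\cdot\sigma\otimes\omega
\]
for a rational function $g$. By \eqref{eq:invariance}, the function $g$ is invariant under rescalings of $f$ and of~$z$.

Since $\eta_t$ is square integrable, one has $\ord(g\omega)>-1$ along every prime divisor of $\Lambda$. On the other hand, $\ord\omega\leqslant0$ by Lemma~\ref{lem:pole}. So $g$ is regular on $\Lambda$. Being homogeneous of degree zero in $f$ and in $z$, it depends only on $t$. Hence $\ord(g\omega)\leqslant0$ along every prime divisor of $\Lambda$.

The transversal slices are quasi-finite over $Y$, and their images contain the general point of every divisor on $Y$. Therefore $\Delta\geqslant0$ over~$C^\circ$. This contradicts Theorem~\ref{thm:Y}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:LG}]
Let $X$ be as in Lemma~\ref{lem:X}. Suppose that $X$ and a normal toric variety $X_0$ are fibres of a flat projective family $\mathcal X$ over a smooth connected curve. The general fibre is a Fano variety of Picard rank one. The variety $\mathcal X$ is normal near $X_0$, and $X_0$ is irreducible. So near $X_0$ the divisor $-K_{\mathcal X}$ is $\QQ$-linearly equivalent to a positive multiple of a relatively ample divisor. Hence $X_0$ is a toric Fano variety, and $\mathcal X$ is klt near $X_0$.

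The sheaves $\OO_{\mathcal X}(\pm K_{\mathcal X})$ are Cohen--Macaulay by \cite[Corollary~5.25]{KM}, so they restrict to the sheaves $\OO_{X_0}(\pm K_{X_0})$. Since $H^1(X_0,-K_{X_0})=0$, the toric boundary $D_0\subset X_0$ is the central fibre of a flat family of anticanonical divisors $D_t\subset X_t$. For a general choice of this family, the general divisor $D_t$ is smooth. By Lemma~\ref{lem:X}, for $X_t$ close to $X$ it is the zero locus of a section of~$E$.

The divisor $D_0$ is a union of lc centres, so it is Du Bois~\cite[\S6.2]{Ko}. By~\cite{St}, the specialization map is then an isomorphism
\[
\operatorname{Gr}_F^0H^d(D_0)\cong\operatorname{Gr}_F^0H^d_{\lim}.
\]
The space $W_0H^d(D_0)$ is the top cohomology of the boundary of the moment polytope of $X_0$, so it is nonzero. Thus $H^d_{\lim}$ has a nonzero class of weight zero, which means that the monodromy has a Jordan block of size $d+1$. This is impossible by the proof of Theorem~\ref{thm:cy}.

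So $X$ does not degenerate to a toric variety. In particular, it has no toric Landau--Ginzburg model.
\end{proof}

\begin{thebibliography}{CKS87}
\small

\bibitem[Am03]{Am03} F.~Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. \textbf{240} (2003).

\bibitem[Am04]{Am04} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004).

\bibitem[BP]{BP} B.~Berndtsson, M.~P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145} (2008).

\bibitem[Bi]{Bi} C.~Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem[BZ]{BZ} C.~Birkar, D.-Q.~Zhang, \emph{Effectivity of Iitaka fibrations and pluricanonical systems of polarized pairs}, Publ. Math. IH\'ES \textbf{123} (2016).

\bibitem[BJ]{BJ} S.~Boucksom, M.~Jonsson, \emph{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. \textbf{4} (2017).

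\bibitem[Br]{Br} J.-L.~Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque \textbf{140--141} (1986).

\bibitem[CDP]{CDP} P.~Candelas, E.~Derrick, L.~Parkes, \emph{Generalized Calabi--Yau manifolds and the mirror of a rigid manifold}, Nuclear Phys. B \textbf{407} (1993).

\bibitem[CKS86]{CKS86} E.~Cattani, A.~Kaplan, W.~Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986).

\bibitem[CKS87]{CKS87} E.~Cattani, A.~Kaplan, W.~Schmid, \emph{$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure}, Invent. Math. \textbf{87} (1987).

\bibitem[CH]{CH} A.~Corti, L.~Heuberger, \emph{Del Pezzo surfaces with $\frac13(1,1)$ points}, Manuscripta Math. \textbf{153} (2017).

\bibitem[CvS]{CvS} S.~Cynk, D.~van Straten, \emph{Calabi--Yau conifold expansions}, arXiv:1210.3249.

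\bibitem[DvG]{DvG} E.~Dardanelli, B.~van Geemen, \emph{Hessians and the moduli space of cubic surfaces}, Contemp. Math. \textbf{422} (2007); arXiv:math/0409322.

\bibitem[DD]{DD} P.~Deligne, A.~Dimca, \emph{Filtrations de Hodge et par l'ordre du p\^ole pour les hypersurfaces singuli\`eres}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{23} (1990).

\bibitem[Do]{Do} I.~Dolgachev, \emph{Classical algebraic geometry. A modern view}, Cambridge University Press, 2012.

\bibitem[Dr]{Dr} J.-M.~Dr\'ezet, \emph{Fibr\'es exceptionnels et vari\'et\'es de modules de faisceaux semi-stables sur $\PP_2(\CC)$}, J. Reine Angew. Math. \textbf{380} (1987).

\bibitem[FFMP]{FFMP} F.~Figueroa, S.~Filipazzi, J.~Moraga, J.~Peng, \emph{Complements and coregularity of Fano varieties}, Forum Math. Sigma \textbf{13} (2025); arXiv:2211.09187.

\bibitem[Fu]{Fu} O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. RIMS \textbf{47} (2011).

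\bibitem[GvG]{GvG} A.~Garbagnati, B.~van Geemen, \emph{The Picard--Fuchs equation of a family of Calabi--Yau threefolds without maximal unipotent monodromy}, Int. Math. Res. Not. (2010).

\bibitem[ILP]{ILP} N.~Ilten, J.~Lewis, V.~Przyjalkowski, \emph{Toric degenerations of Fano threefolds giving weak Landau--Ginzburg models}, J. Algebra \textbf{374} (2013).

\bibitem[KK]{KK} M.~Kashiwara, T.~Kawai, \emph{The Poincar\'e lemma for variations of polarized Hodge structure}, Publ. RIMS \textbf{23} (1987).

\bibitem[KP]{KP} A.~Kasprzyk, V.~Przyjalkowski, \emph{Laurent polynomials in mirror symmetry: why and how?}, arXiv:2112.15339.

\bibitem[Ka]{Ka} M.~Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007).

\bibitem[KW]{KW} R.~Kiehl, R.~Weissauer, \emph{Weil conjectures, perverse sheaves and $l$-adic Fourier transform}, Springer, 2001.

\bibitem[Ko]{Ko} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

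\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LX]{LX} C.~Li, C.~Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).

\bibitem[LPT]{LPT} K.~Loginov, V.~Przyjalkowski, A.~Trepalin, \emph{$G$-coregularity of del Pezzo surfaces}, arXiv:2501.17483.

\bibitem[PrSh]{PrSh} Yu.~Prokhorov, V.~Shokurov, \emph{The first main theorem on complements: from global to local}, Izv. Math. \textbf{65} (2001).

\bibitem[Prz13]{Prz13} V.~Przyjalkowski, \emph{Weak Landau--Ginzburg models for smooth Fano threefolds}, Izv. Math. \textbf{77} (2013).

\bibitem[Prz18]{PrzToric} V.~Przyjalkowski, \emph{Toric Landau--Ginzburg models}, Russian Math. Surveys \textbf{73} (2018).

\bibitem[PS]{PS} V.~Przyjalkowski, C.~Shramov, \emph{Existence of weak Landau--Ginzburg models for weighted complete intersections}, arXiv:2610.38727.

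\bibitem[Ro]{Ro} J.\,C.~Rohde, \emph{Maximal automorphisms of Calabi--Yau manifolds versus maximally unipotent monodromy}, Manuscripta Math. \textbf{131} (2010).

\bibitem[Sa90]{Sa90} M.~Saito, \emph{Mixed Hodge modules}, Publ. RIMS \textbf{26} (1990).

\bibitem[Sa91]{Sa91} M.~Saito, \emph{On Koll\'ar's conjecture}, Proc. Sympos. Pure Math. \textbf{52}, Part 2 (1991).

\bibitem[Sa93]{Sa93} M.~Saito, \emph{On $b$-function, spectrum and rational singularity}, Math. Ann. \textbf{295} (1993).

\bibitem[St]{St} J.~Steenbrink, \emph{Cohomologically insignificant degenerations}, Compositio Math. \textbf{42} (1981).

\bibitem[Wi]{Wi} E.~Witten, \emph{Phases of $N=2$ theories in two dimensions}, Nuclear Phys. B \textbf{403} (1993).

\end{thebibliography}

\end{document}
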